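\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\de}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\interior}{int}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{note}{Note}

\begin{document}

\title{Distortion of High Dimensional Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov asked whether every knot can be isotoped to have distortion below a
fixed constant. For closed connected submanifolds of dimension $n\geq3$ we show
that the answer is yes, with a constant depending only on the ambient
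dimension, in every codimension $\geq3$, and in codimension $2$ when the
complement has abelian fundamental group. When distortion is measured against
the round metric instead, we show that the answer is no for $n$-knots, for
every $n\geq3$.
\end{abstract}

\maketitle

\section{Introduction and statements of Theorems}

\begin{defin}
Let $Z\subset\R^N$ be compact and connected, and let $d_Z(x,y)$ be the infimum
of the lengths of paths in $Z$ from $x$ to $y$. The \emph{distortion} of $Z$ is
\[
 \delta(Z)=\sup_{x\neq y\in Z}\frac{d_Z(x,y)}{|x-y|}.
\]
For a smooth closed connected submanifold $M\subset\R^N$, we write $\delta[M]$
for the infimum of $\delta(M')$ over all $M'$ smoothly isotopic to $M$.
\end{defin}

Gromov showed that small distortion restricts topology; for instance $Z$ is
simply connected if $\delta(Z)<\pi/2$ \cite{G99}. He asked in \cite{G83} whether
every knot in $\R^3$ has a representative of distortion less than $100$. Pardon
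\cite{P} answered this in the negative: torus knots satisfy
\[
 \delta[T_{p,q}]\geq\tfrac1{160}\min(p,q).
\]
Other lower bounds are due to Gromov and Guth \cite{GG}, to Blair, Campisi,
Taylor and Tomova \cite{BCTT}, and to Vasudevan \cite{V}. All of these concern
curves. We take up the question for submanifolds of dimension $n\geq3$, where we
know of no published answer. There it has a second natural form, since the
intrinsic geometry of a sphere is no longer determined by its size (compare
\cite{G78}).

\begin{defin}
Give $S^n$ its round path metric. The \emph{bi-Lipschitz distortion} of a smooth
embedding $F:S^n\to\R^{n+2}$ is $\beta(F)=\Lip(F)\Lip(F^{-1})$, where the image
carries the Euclidean distance. For an $n$-knot $K$, let $\beta[K]$ be the
infimum of $\beta(F)$ over all $F$ whose image is isotopic to $K$. Given a
homeomorphism $\eta$ of $[0,\infty)$, we call $F$ \emph{$\eta$-quasisymmetric} if
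\[
 \frac{|F(x)-F(y)|}{|F(x)-F(z)|}\leq
 \eta\left(\frac{d_{S^n}(x,y)}{d_{S^n}(x,z)}\right)
 \qquad\text{whenever } x\neq z .
\]
\end{defin}

\begin{note}
We always have $\delta[K]\leq\beta[K]$, and parametrization by arc length gives
equality when $n=1$. Every $F$ is $\eta$-quasisymmetric with
$\eta(t)=\beta(F)t$.
\end{note}

\begin{defin}
Let $\Omega\subset\R^N$ be a compact connected domain with smooth boundary, and
let $M\subset\interior\Omega$ be a smooth closed connected submanifold with
closed tubular neighborhood $T$. Put $E=\Omega\setminus\interior T$. We say $M$
is \emph{plain} in $\Omega$ if the pair $(E,\de T)$ is $1$-connected, that is,
if every path in $E$ with ends on $\de T$ is homotopic rel ends into $\de T$.
\end{defin}

\begin{defin}
A number $\theta\in(0,\pi]$ is an \emph{Alexander angle} of an $n$-knot $K$ if
the knot group acts on the Euclidean plane by isometries, with no global fixed
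point, so that a meridian acts as a rotation through $\theta$.
\end{defin}

\begin{note}
An equivalent condition is $H^1(\R^{n+2}\setminus K;\C_t)\neq0$, where a meridian
acts on $\C_t$ by $t=e^{\pm i\theta}$. By an observation of Burde and de Rham
\cite{dR}, this says that $e^{i\theta}$ is a root of the first Alexander
polynomial.
\end{note}

\begin{thm}\label{flex}
For each $N\geq5$ there is a constant $C(N)$ such that,  if $M$ is plain in
$\Omega\subset\R^N$ and $\dim M\geq3$, then $\delta[M]\leq C(N)\,\delta(\Omega)$.
\end{thm}

\begin{thm}\label{rigid}
For each $n\geq3$ and each $\eta$ there is $\theta_0(n,\eta)>0$ such that, if
$F:S^n\to\R^{n+2}$ is a smooth $\eta$-quasisymmetric embedding, then every
Alexander angle of $F(S^n)$ is at least $\theta_0(n,\eta)$.
\end{thm}

These lead to opposite answers to the two forms of Gromov's question. The first
is our main result.

\begin{thm}\label{main}
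Let $M\subset\R^N$ be a smooth closed connected submanifold of dimension
$n\geq3$, with $N\geq5$. Then $\delta[M]\leq C(N)$ in each of these cases:
\begin{enumerate}
\item[(a)] $N-n\geq3$;
\item[(b)] $N-n=2$ and $\pi_1(\R^N\setminus M)$ is abelian;
\item[(c)] $N-n=1$ and $M$ is simply connected.
\end{enumerate}
\end{thm}

\begin{thm}\label{cables}
For every $n\geq3$ there are smooth $n$-knots $K_1,K_2,\dots$ in $\R^{n+2}$ with
$\beta[K_w]\to\infty$. In fact, for each $\eta$, only finitely many of them are
realized by smooth $\eta$-quasisymmetric embeddings. The numbers $\delta[K_w]$
are nevertheless bounded.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{flex} with $\Omega$ a large round ball, so that
$\delta(\Omega)=1$. In case (a), $E$ is simply connected and $\de T$ is
connected. In case (b), $\de T$ is connected and a meridian generates
$\pi_1(E)$. In case (c), each of the two components of $E$ contains one
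component of $\de T$, and is simply connected by van Kampen's theorem. So $M$ is
plain in all three cases.
\end{proof}

Theorem \ref{cables} is proved in \S4, where we also see that the high
dimensional analogs of torus knots have bounded $\delta$.

\begin{note}
We do not decide whether $\delta[K]$ is bounded over \emph{all} $n$-knots in
$\R^{n+2}$. By Theorem \ref{main}, a knot with $\delta[K]>C(n+2)$ would have to
have a nonabelian group. The constant $C(N)$ comes from a compactness argument
and is not explicit.
\end{note}

\begin{note}
The idea of creating shortcuts in a manifold of dimension $\geq3$ without
changing its topology, under a surjectivity hypothesis on $\pi_1$, goes back to
Walsh's work on monotone maps \cite{Wh}. Ferry and Okun \cite{FO} used such maps
to approximate length metrics by Riemannian ones. Here the shortcuts have to be
made by an ambient isotopy, and with bounds at every scale. Lemma \ref{links} is
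a descending link argument in the manner of Bestvina and Brady \cite{BB}. The
device of amplifying one seed knot by satellites of large degree, which we use
in \S4, was applied to the width of $n$-knots by Freedman and Hillman \cite{FH}.
\end{note}

\section{Proof of Theorem \ref{flex}}

We shall spread $M$ through $\Omega$ by attaching tubes along a fine graph, and
then restore its isotopy class by cancelling the tubes with $2$-handles. The
danger is that the new handles come close to one another and spoil the
distortion at a smaller scale. We avoid it by making every handle of bounded
size, with boundedly many near each point. Plainness is used only in the first
lemma. Write $n=\dim M$ and $\rho(z)=\dist(z,M)$.

\begin{lemma}\label{morse}
There is a continuous function $f\geq0$ on a neighborhood of $\Omega$, smooth
off $M$, such that $M=\{f=0\}$, $\Omega=\{f\leq1\}$, and $f=\rho$ near $M$. Its
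critical points off $M$ form a finite set $P\subset\interior\Omega$. Near each of
them
\[
 f=\mathrm{const}+|y|^2-|x|^2
\]
in orthonormal coordinates $(x,y)\in\R^k\times\R^{N-k}$, with $k\geq2$.
\end{lemma}

\begin{proof}
Wall's theorem \cite{Wa} says that a compact $N$-dimensional cobordism which is
$r$-connected relative to one end, with $r\leq N-4$, can be built on that end
without handles of index $\leq r$. Taking $r=1$ gives a Morse function on $E$,
increasing from $\de T$ to $\de\Omega$, with no critical points of index $0$ or
$1$. Adjust it on collars, and extend it by $\rho$ over $T$ and slightly past
$\de\Omega$. By the disc theorem, a diffeomorphism supported near $P$ makes the
Morse charts isometric on small balls.
\end{proof}

Suppose the theorem fails. Then there are plain pairs
$M_j\subset\Omega_j\subset\R^N$, with $n$ fixed, such that
$\delta[M_j]/\delta(\Omega_j)\to\infty$. From now on ``bounded'' means bounded
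independently of $j$ and of position in $\R^N$. We freely discard finitely many
$j$, and we usually omit the subscript.

Distortion is invariant under dilation. Dilate the $j$th pair, carrying $f$
along, by a factor so large that the following hold.
\begin{itemize}
\item $M$, $\de\Omega$ and the points of $P$ are at mutual distances greater than
$3j$. In a ball of radius $j$ about any of its points, each of $M$ and
$\de\Omega$ is a single graph over its tangent plane, with $C^j$ norm at most
$1/j$.
\item On $\{\rho\leq j\}$ the function $f$ is a multiple of $\rho$, and it is
larger everywhere else. Within distance $j$ of a point of $P$ it has the form in
Lemma \ref{morse}, up to a positive factor.
\item The function $f$ is defined on the $j$-neighborhood of $\Omega$. There the
unit field $\xi=-\nabla f/|\nabla f|$ satisfies
$|D\xi(z)|\leq2/\min\{j,\dist(z,M\cup P)\}$.
\end{itemize}
The last estimate holds near $M$ and $P$ by the explicit form of $f$, and on the
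compact remainder because of the dilation.

Put $R=10^5$, and let $V$ be a maximal $1$-separated subset of
$\Omega\cap\{\rho\geq R\}$. Its points are the \emph{vertices}. Order them so
that $f$ is nondecreasing. Join two vertices by a straight \emph{edge} if their
distance is at most $10$. Call a vertex $v$ \emph{low} if $\rho(v)\leq2R$, and in
that case call the segment from $v$ to the nearest point of $M$ its \emph{foot}.
The low vertices precede all the others.

\begin{lemma}\label{links}
Let $v$ be a vertex which is not low. Then $v$ has an earlier neighbor. There is
a ball $B_v$ centered at $v$, of radius between $100$ and $6R$ and at distance at
least $R$ from $M$, in which any two earlier neighbors of $v$ are joined by an
edge path through earlier vertices.
\end{lemma}

\begin{proof}
Call a point $z\in\Omega\cap\{\rho\geq R\}$ \emph{deep} if $f<f(v)$ on the closed
unit ball about $z$. Every deep point is within $1$ of an earlier vertex, so a
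path of deep points is shadowed by an edge path through earlier vertices. Let $w$
range over $v$ and its earlier neighbors. It suffices to find deep points $w'$
with $|w-w'|\leq5$, and to join them by paths of deep points whose
$1$-neighborhoods lie in $B_v$.

Suppose first that $\dist(v,P)\geq R$, and take $B_v$ of radius $100$. On $B_v$
the field $\xi$ is within $1/100$ of $u=\xi(v)$. Hence $f$ strictly decreases
along any segment in $B_v$ making an angle of at most $\pi/3$ with $u$. Put
$w'=w+3u$. The points $w+\tau u$ with $3\leq\tau\leq50$ are deep, as one sees by
following segments from $w$. The points between $w+50u$ and $v+50u$ are deep, as
one sees by following segments from $v$.

Now suppose that $v$ is within $R$ of a critical point. Take $B_v$ of radius
$6R$, and put $q=|y|^2-|x|^2$ in the coordinates at that point. Obtain $w'$ from
$w=(x,y)$ by moving $x$ radially outward by $3$ (in any direction if $x=0$) and
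moving $y$ toward $0$ by $\min(3,|y|)$. On the unit ball about $w'$ we have
\[
 q\leq(|y|^2+1)-(|x|+2)^2<q(w)\leq q(v),
\]
so $w'$ is deep. It stays deep as its $x$-coordinate moves further out, until it
reaches the set $\{|x|=3R,\ |y|\leq2R\}$. This set consists of deep points because
$q(v)\geq-R^2$, and it is path connected because $k\geq2$.
\end{proof}

We now list the edges and feet, going through the vertices in order. At $v$ we
list first its \emph{stem}: this is the foot if $v$ is low, and otherwise an edge
to a chosen earlier neighbor $w_0$. Then we list the remaining edges $e=vw$ with
$w$ earlier than $v$. To each of these we assign a \emph{circuit} $\gamma_e$.
\begin{itemize}
\item If $v$ is not low, $\gamma_e$ consists of $e$, a simple path from $w$ to
$w_0$ given by Lemma \ref{links}, and the stem of $v$.
\item If $v$ is low, $\gamma_e$ consists of $e$, the feet of $v$ and $w$, and a
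short arc in $M$ between them. In this case let $B_v$ be the ball of radius $3R$
about $v$.
\end{itemize}
Thus $\gamma_e\subset B_v$, and
\begin{equation}\tag{$\ast$}
 \text{$\gamma_e$ runs once over $e$, and every other edge or foot in it is
 listed before $e$.}
\end{equation}
Since $V$ is $1$-separated, a ball of fixed radius meets a bounded number of
edges, feet and circuits.

By a \emph{patch} on $M$ we mean a compact $(n+1)$-dimensional submanifold
$W\subset\R^N$ whose boundary consists of two smooth faces, $U$ and $\de_+W$,
meeting at a corner along $\de U$. We require that $U=W\cap M$, and that $W$
leave $M$ orthogonally along $U$. Put
\[
 M[W]=(M\setminus U)\cup\de_+W,
\]
with the corner rounded. We shall build a patch with a handle for each vertex,
edge, foot and circuit.

At each stage of the construction, the $j$th \emph{picture} consists of $M_j$ and
finitely many parametrized \emph{pieces}: arcs, discs and handles. Each piece lies
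within a bounded distance of the vertex, edge, foot or circuit to which it
belongs, which we call its \emph{site}. Call the sequence of pictures \emph{tame}
if the following holds. After arbitrary translations, every subsequence has a
further subsequence in which the pieces converge smoothly on compact sets, the
limit pieces are embedded, and they meet one another and the limit of $M_j$ only
in the prescribed way. In such a \emph{limit picture}, $M$ is an $n$-plane or is
empty. The next lemma reduces the uniformity of the construction to qualitative
statements about limit pictures.

\begin{lemma}\label{tame}
Suppose that a new piece is to be added to a tame sequence at each of a set of
sites, inside a prescribed open neighborhood of the site of fixed radius. Suppose
that, in any limit of a tame sequence in which some of these pieces have been
added, any one missing piece can be added. Then for large $j$ all the pieces can
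be added so that the sequence remains tame.
\end{lemma}

\begin{proof}
Color the sites with boundedly many colors, so that the prescribed neighborhoods
of sites of the same color are at distance at least $1$. Treat one color at a
time. Its sites can then be handled independently.

Translate each site to the origin and consider the pieces meeting a fixed large
ball. By tameness these local pictures accumulate, as $j\to\infty$, on a compact
set of limit pictures. A new piece in a limit picture persists, varying
continuously, under small smooth perturbations of that picture. Indeed, the
attaching conditions are restored by a small isotopy near the boundary of the
piece, while embeddedness and disjointness are open conditions. Cover the compact
set by the interiors of finitely many closed neighborhoods carrying such
continuous choices. For large $j$ every local picture lies in one of them, and we
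use the corresponding choice. Along any convergent sequence of local pictures,
one choice is used infinitely often, so the new pieces subconverge to an
admissible piece.
\end{proof}

\begin{lemma}\label{build}
There is a tame sequence of patches $W$, each consisting of a collar
$U\times[0,1]$, a $0$-handle for each vertex, a $1$-handle for each edge or foot,
and a $2$-handle for each circuit. The attaching circle of a $2$-handle runs once
over each $1$-handle of its circuit, and over no other $1$-handle.
\end{lemma}

\begin{proof}
The $0$-handles are parallel flat $(n+1)$-balls of radius $1/10$ centered at the
vertices. We add the other pieces in several rounds, applying Lemma \ref{tame} in
each round. So we need only say how to add a single piece to a limit picture.
Corners away from $M$ are rounded as we go.

\emph{The $1$-handles.} For each edge or foot choose a smooth core arc in its
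open $1$-neighborhood. At a vertex the arc starts on the boundary of the
$0$-handle and leaves it radially. The core of a foot ends orthogonally on $M$.
By general position the core can be chosen to miss the other cores and, except at
its ends, to miss $M$ and the $0$-handles.

When all cores are in place, thicken them to thin handles $D^1\times D^n$. This
requires a rank $n$ subbundle of the normal bundle of the core, prescribed at the
ends. If $n\leq N-2$, the subbundle can be chosen either to match or not to match
given orientations at the two ends. By $(\ast)$ we can prescribe this choice for
each edge, in the order of the list, so that every circuit preserves orientation.
(Along the short arcs in $M$ we use local orientations of $M$.) If $n=N-1$, the
circuits preserve orientation automatically. Each foot handle now meets $M$ in a
small $n$-disc, and we take it to be a product near that disc.

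\emph{The collar.} For each circuit which visits $M$, join the boundaries of its
two discs by an arc in $M\cap B_v$. Since $n\geq3$, these arcs can be chosen
disjoint from each other and from the remaining discs. Along each arc choose a
unit normal field to $M$ extending the directions of the two feet. If $n=N-1$
this is possible because the feet are on the same side of $M$. If $n=N-2$, a full
twist of the field changes the linking number of $M$ with the pushed off circuit
by one, and we make this number zero. If $n\leq N-3$, the complement of $M$ in
$B_v$ is simply connected. So in every codimension the pushed off circuit is null
homotopic in $B_v\setminus M$. The same is true of the other circuits, whose
balls miss $M$.

When all these arcs are in place, thicken each to a narrow strip in $M$, and
erect a low wall on the strip in the direction of the field. The result is a
patch $Q$. Its face $U$ is the union of the discs and strips, and the walls
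together with the bottoms of the foot handles form a collar on $U$.

\emph{The $2$-handles.} Represent a circuit by an embedded circle $c$ in the
interior of $\de_+Q$, running once over each of its $1$-handles and over no
others. Since $n\geq3$, we can take $c$ disjoint from the circles already chosen.
Prolong $Q$ slightly outward along $c$ to get a narrow annulus, with outer
boundary $c'$. By the preceding step $c'$ bounds a singular disc in
$B_v\setminus M$.

The patch $Q$ is a thin thickening of a spine $S$ of dimension at most $2$, made
of a graph and the normal ribbons over the arcs in $M$. As $N\geq5$, we can move
the disc off $S$. Shrinking the handles to their cores gives a homeomorphism from
$\R^N\setminus(M\cup Q)$ to $\R^N\setminus(M\cup S)$ which fixes $c'$ and moves
points by less than $1$. Its inverse moves the disc off $Q$. Add the annulus, and
use general position once more. We obtain an embedded disc $D$ with boundary $c$,
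lying within distance $2$ of $B_v$, whose interior misses $M\cup Q$ and the discs
already chosen.

When all discs are in place, we thicken them. The normal bundle of $c$ in
$\de_+Q$ has rank $n-1$, and is orientable by our choice of $1$-handles. It
therefore defines a loop of oriented $(n-1)$-planes in the trivial rank $N-2$
normal bundle of $D$. Since $2\leq n-1\leq N-2$, every such loop is null
homotopic in the oriented Grassmannian. So the subbundle extends over $D$, and $D$
thickens to a thin handle $D^2\times D^{n-1}$ attached to $Q$.
\end{proof}

Let $M'=M[W]$. The collars are tame, so the corner along $\de U$ can be rounded
at a fixed small radius. Then translates of $M'_j$ subconverge smoothly, with
multiplicity one, to the manifolds built in the same way from the limit pictures.

\begin{lemma}\label{isotopic}
$M'$ is smoothly isotopic to $M$.
\end{lemma}

\begin{proof}
Go through the list backwards, cancelling handles of $W$. Suppose the last
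remaining item $e$ is not a stem. By $(\ast)$, the $2$-handle of $\gamma_e$ runs
once over the $1$-handle of $e$, and no other remaining $2$-handle runs over it.
So these two handles cancel. Suppose instead that the last item is the stem of
$v$. Then its $1$-handle is the only remaining handle attached to the $0$-handle
of $v$, no remaining $2$-handle runs over it, and again the two cancel. Hence $W$
is diffeomorphic, relative to $U$, to the collar $U\times[0,1]$ with its upper
corner rounded. Sliding $U$ across this embedded product gives the isotopy.
\end{proof}

\begin{lemma}\label{local}
For each $r>0$ there is a constant $C_r$, independent of $j$, such that
$d_{M'}(x,y)\leq C_r|x-y|$ whenever $x,y\in M'$ and $|x-y|\leq r$.
\end{lemma}

\begin{proof}
We first check that every nonempty limit $M'_\infty$ of translates of $M'_j$ is
connected. The corresponding limit of $\Omega\cap\{\rho\geq R\}$ is $\R^N$, a
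half-space, or the complement of the $R$-neighborhood of an $n$-plane. The limit
vertices are $1$-dense in it, so those in any one component are connected by
edges. In the third case each component contains low vertices, whose feet reach
the plane. Hence the limit of $M[Q]$ is connected. The manifold $M'_\infty$ is
obtained from it by surgery on a locally finite family of disjoint circles, and
this does not disconnect a manifold of dimension $\geq3$.

If the lemma fails, take pairs $x_j,y_j$ with $|x_j-y_j|\leq r$ along which the
ratio of the two distances tends to infinity. Translate $x_j$ to the origin and
pass to a limit. If the two points have the same limit, smooth convergence with
multiplicity one makes the ratio tend to $1$. Otherwise their limits are joined
by a compact path in $M'_\infty$, and nearby paths in $M'_j$ keep the ratio
bounded. Both cases are contradictions.
\end{proof}

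We can now finish. Every point of $\Omega$ is within $R+1$ of a vertex, so there
is a fixed $r$ such that each of $M'$ and $\Omega$ lies within distance $r$ of the
other. Let $x,y\in M'$ with $|x-y|\geq r$. Choose points of $\Omega$ within $r$ of
$x$ and $y$, and join them by a path in $\Omega$ of length at most
$3\delta(\Omega)|x-y|$. Cut the path into at most $4\delta(\Omega)|x-y|/r$ pieces
of length at most $r$. Replace each division point by a point of $M'$ within
distance $r$, using $x$ and $y$ at the ends. Consecutive points are at most $3r$
apart, so Lemma \ref{local} gives
\[
 d_{M'}(x,y)\leq12\,C_{3r}\,\delta(\Omega)\,|x-y|.
\]
For $|x-y|\leq r$ this follows directly from the same lemma. By Lemma
\ref{isotopic}, the ratios $\delta[M_j]/\delta(\Omega_j)$ are bounded, contrary
to their choice. \qed

\section{Proof of Theorem \ref{rigid}}

Put $N=n+2$, $K=F(S^n)$, $X=\R^N\setminus K$ and $\rho(x)=\dist(x,K)$. In this
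section $C$ denotes constants depending only on $n$ and $\eta$. By a theorem of
Tukia and V\"ais\"al\"a \cite{TV} on quasisymmetric maps of connected spaces, we
may assume $\eta(t)=C\max(t^a,t^{1/a})$, where $0<a\leq1$ depends only on the
original $\eta$. Fix $s=2+1/a$.

We shall compare the twisted de Rham complex of $X$ with the untwisted one. The
first lemma bounds the difference between them. We have no bound on the volume of
$K$, so in place of the Gauss integral we use a spanning ball in hyperbolic
space.

\begin{lemma}\label{gauge}
There is a smooth closed real $1$-form $A$ on $X$ with $|A|\leq C/\rho$ and
$\int_\gamma A=\lk(\gamma,K)$ for every loop $\gamma\subset X$.
\end{lemma}

\begin{proof}
Regard $\Hyp^{N+1}$ as the half-space of points $(x,h)\in\R^N\times(0,\infty)$,
and $\Hyp^{n+1}$ as the unit ball. Extend $F$ by sending the point at depth $r$
below $u\in S^n$ to $(F(u),\diam F(B(u,r)))$. This standard extension of a
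quasisymmetric map is a quasi-isometric embedding, with constants depending only
on $n$ and $\eta$; see \cite[\S7]{BS}. After changing it by a bounded distance, it
is a $C$-Lipschitz map $\widehat F:\Hyp^{n+1}\to\Hyp^{N+1}$ with continuous
boundary values $F$. Its image has bounded height and lies in
$\{\rho(x)\leq Ch\}$.

Let $\Sigma$ be the image under $\widehat F$ of the fundamental class. It is a
closed current of codimension $2$. It has mass at most $C$ in each hyperbolic
unit ball, since the preimage of such a ball has bounded diameter. Average
$\Sigma$ over the maps $(x,h)\mapsto(x+hb,\lambda h)$, using a smooth probability
density supported near $(b,\lambda)=(0,1)$. These maps are right translations in
the group of maps $z\mapsto hz+x$, on which the hyperbolic metric is left
invariant. So the average is a smooth closed $2$-form $\omega$ of hyperbolic norm
at most $C$, hence of Euclidean norm at most $C/h^2$. Its support again has
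bounded height and lies in $\{\rho(x)\leq Ch\}$.

Let $A$ be the integral of $\omega$ along the vertical fibers over $X$. It is
smooth and closed, and
\[
 |A(x)|\leq\int_{\rho(x)/C}^\infty\frac{C\,dh}{h^2}\leq\frac{C}{\rho(x)}.
\]
The period $\int_\gamma A$ is the average of the intersection numbers of
$\gamma\times(0,\infty)$ with the translates of $\Sigma$. Each translate projects
to a singular $(n+1)$-ball in $\R^N$ bounded by $K$. So each of these numbers is
$\lk(\gamma,K)$, up to a fixed sign which we absorb into $A$.
\end{proof}

The second lemma is a weighted Poincar\'e lemma relative to $K$.

\begin{lemma}\label{poincare}
Let $\alpha$ be a smooth complex $1$-form on $X$ with $|\alpha|\leq\rho^{s-1}$ and
$|d\alpha|\leq\epsilon\rho^{s-2}$. Then there is a smooth function $g$ on $X$ with
\[
 |g|\leq C\rho^s,\qquad|\alpha-dg|\leq C\epsilon\rho^{s-1}.
\]
\end{lemma}

\begin{proof}
Extend $\alpha$ continuously by zero on $K$. Cutting $\alpha$ off smoothly at
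distance about $\tau$ from $K$ adds only $O(\tau^{s-2})$ to the bound on
$d\alpha$. Apply Stokes' theorem and let $\tau\to0$. For any flat triangle
$\Delta$ with a vertex on $K$, we get
\begin{equation}\label{triangle}
 \Bigl|\int_{\de\Delta}\alpha\Bigr|\leq\epsilon(\diam\Delta)^s.
\end{equation}

We claim that
\begin{equation}\label{chord}
 \Bigl|\int_{[p,q]}\alpha\Bigr|\leq C\epsilon|p-q|^s
 \qquad\text{for all }p,q\in K.
\end{equation}
Divide a shortest arc from $F^{-1}(p)$ to $F^{-1}(q)$ into $2^k$ equal parts, and
let $\Pi_k$ be the polygon through the images of the division points. Compare a
part with the distance from one of its ends to the farther end of the whole arc.
This shows that each side of $\Pi_k$ has length at most
\[
 \ell_k=\eta(2^{1-k})\,\eta(1)\,|p-q|\leq C2^{-ak}|p-q|.
\]
Since $as>1$, we have $|\int_{\Pi_k}\alpha|\leq2^k\ell_k^s\to0$. The polygons
$\Pi_k$ and $\Pi_{k+1}$ differ by $2^k$ triangles, so by \eqref{triangle} their
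integrals differ by at most $\epsilon2^k(2\ell_{k+1})^s$. Summing over $k$ proves
\eqref{chord}.

Take a Whitney cover of $X$ by balls $B_i=B(x_i,\rho(x_i)/2)$ of bounded overlap,
with a partition of unity $\phi_i$ satisfying $|d\phi_i|\leq C/\rho$. Let $p_i$ be
a point of $K$ nearest to $x_i$, and for $x\in B_i$ put
\[
 g_i(x)=\int_{[p_i,x_i]}\alpha+\int_{[x_i,x]}\alpha .
\]
Then $|g_i|\leq C\rho^s$, and the usual Poincar\'e lemma on $B_i$ gives
$|\alpha-dg_i|\leq C\epsilon\rho^{s-1}$. For $x\in B_i\cap B_l$, cut the pentagon
$p_i\,x_i\,x\,x_l\,p_l$ into three triangles with vertex $p_i$. Then
\eqref{triangle} and \eqref{chord} give $|g_i(x)-g_l(x)|\leq C\epsilon\rho(x)^s$.
Put $g=\sum\phi_ig_i$. On $B_l$ we have
\[
 dg-\alpha=\sum_i\phi_i\,(dg_i-\alpha)+\sum_i(g_i-g_l)\,d\phi_i,
\]
and the lemma follows.
\end{proof}

Now let $\theta$ be an Alexander angle of $K$. The differential
$d_\theta=d+i\theta A\wedge{}$ computes $H^*(X;\C_t)$, so it has a nonzero class
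in degree one. For a smooth $1$-form on $X$ put
$\|\alpha\|=\sup|\alpha|/\rho^{s-1}$, and let $\mu$ be the infimum of $\|\alpha\|$
over the representatives of this class.

The class vanishes on a deleted tubular neighborhood of $K$, which is homotopy
equivalent to $S^n\times S^1$, because $t\neq1$. It also vanishes on the simply
connected complement of a large ball. So it has a representative with compact
support in $X$, and $\mu<\infty$. It has a nonzero period on some compact twisted
cycle, so $\mu>0$.

Let $\alpha$ be any representative of finite norm. Since
$d\alpha=-i\theta A\wedge\alpha$, Lemma \ref{gauge} gives
$|d\alpha|\leq C\theta\|\alpha\|\rho^{s-2}$. Lemma \ref{poincare}, applied to
$\alpha/\|\alpha\|$, provides a function $g$ with $|g|\leq C\|\alpha\|\rho^s$ and
$\|\alpha-dg\|\leq C\theta\|\alpha\|$. Using Lemma \ref{gauge} again,
\[
 \mu\leq\|\alpha-d_\theta g\|\leq\|\alpha-dg\|+\theta\|gA\|
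 \leq C\theta\|\alpha\|.
\]
Taking the infimum over $\alpha$ gives $\mu\leq C\theta\mu$, and so
$\theta\geq1/C$. \qed

\section{Examples}

The torus knot $T_{p,q}$ is the link of the plane curve singularity
$z_0^p+z_1^q=0$. Consider the link of any isolated hypersurface singularity in
$\C^{m+1}$ with $m\geq2$, such as
\[
 z_0^{a_0}+z_1^{a_1}+\dots+z_m^{a_m}=0 .
\]
It is a connected $(2m-1)$-manifold in $S^{2m+1}$, and its complement fibers over
the circle with simply connected fiber \cite{M}. So the complement has
fundamental group $\Z$. After stereographic projection, Theorem \ref{main}(b)
bounds $\delta$ for all these isotopy classes by $C(2m+1)$, whatever the
exponents. Pardon's inequality therefore has no analog for them.

Theorem \ref{main}(a) applies to all of Haefliger's knotted spheres
$S^{4k-1}\subset\R^{6k}$ \cite{H}. With Whitney's embedding theorem, it also shows
that every closed connected smooth manifold of dimension $n\geq3$ embeds in
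$\R^{2n}$ with distortion bounded in terms of $n$ alone. Above that bound,
distortion places no restriction on the fundamental group or on the
diffeomorphism type.

Our last examples have nonabelian groups, and they use Theorem \ref{flex} with a
knotted domain $\Omega$.

\begin{proof}[Proof of Theorem \ref{cables}]
Let $J\subset\R^{n+2}$ be the iterated Artin spin of the trefoil. Its group is
$\langle a,b\mid aba=bab\rangle$, with $a$ a meridian. Let $\zeta=e^{i\pi/3}$.
Since $\zeta^2-\zeta+1=0$, the rotations
\[
 a(z)=\zeta z,\qquad b(z)=\zeta(z-1)+1
\]
of $\C$ satisfy the relation. They have no common fixed point. Fix a closed
tubular neighborhood $\Omega\cong S^n\times D^2$ of $J$.

For $w\geq1$, take an unknotted $n$-sphere $O\subset S^{n+2}$ and a disjoint
embedded circle which links it $w$ times. Circles are unknotted in $S^{n+2}$, so
the exterior of this circle is $S^n\times D^2$. Identify it with $\Omega$, and
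let $K_w$ be the image of $O$. Deleting a circle from $S^{n+2}\setminus O$ does not
change the fundamental group. Hence $\pi_1(\Omega\setminus K_w)$ is infinite
cyclic, generated by a meridian $m$ of $K_w$. So $K_w$ is plain in $\Omega$, and
Theorem \ref{flex} gives
\[
 \delta[K_w]\leq C(n+2)\,\delta(\Omega)\qquad\text{for all }w .
\]

The circle factor of $\de\Omega$ represents $m^w$ inside $\Omega$ and $a$ outside
it. By van Kampen's theorem the group of $K_w$ is
\[
 \langle a,b,m\mid aba=bab,\ a=m^w\rangle .
\]
Setting $m(z)=e^{i\pi/(3w)}z$ extends the action above, so $\pi/(3w)$ is an
Alexander angle of $K_w$. By Theorem \ref{rigid}, $K_w$ has no smooth
$\eta$-quasisymmetric representative once $\pi/(3w)<\theta_0(n,\eta)$. Taking
$\eta$ linear shows that $\beta[K_w]\to\infty$.
\end{proof}

\end{document}
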